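\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\mathop{\mathrm{diam}}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\step}[1]{\par\medskip{\bf Step #1}.}
\newcommand{\argu}[1]{\par\medskip{\sc Argument for Step #1}.}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{The maximum of the Gaussian free field on planar percolation clusters:
local traps against homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every supercritical parameter $p$ of bond percolation on $\Z^2$, we determine the leading
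order of the maximum of the Gaussian free field on the infinite cluster, and of the cover time
of the cluster in a wired box. The answer involves the effective conductivity $a_h$ and the cost
$\kappa$ of a trap per unit of resistance, whose existence we prove. The value predicted by
homogenization is correct if and only if $\kappa\ge4\pi a_h$, and this fails for all
$p\in[0.8,0.99999]$. Hence the theorem of Schweiger and Zeitouni for $p$ close to one does not extend to
the whole supercritical phase. For $\kappa<4\pi a_h$ we show that the centered maximum
converges to a Gumbel law, shifted by the logarithm of the mass of a subcritical Liouville measure.
\end{abstract}


\section{A short account of extremes on percolation clusters, and a competition
between homogenization and traps}

The maximum of the Gaussian free field in a box of side $N$ in $\Z^2$ is known in great detail.
Bolthausen, Deuschel \& Giacomin \cite{BDG} found its leading order, a multiple of $\log N$.
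Bramson, Ding \& Zeitouni \cite{BDZ} proved that the centered maximum converges to a randomly
shifted Gumbel law, and Biskup \& Louidor \cite{BL2} related the shift to the critical Liouville
measure. The same leading constant governs the time a random walk needs to visit every site,
computed by Dembo, Peres, Rosen \& Zeitouni \cite{DPRZ}. By the work of Ding, Lee \& Peres
\cite{DLP} and of Zhai \cite{Zh}, this link between maximum and cover time holds on general graphs.

\medskip

On large scales, a supercritical percolation cluster behaves like the full lattice with a reduced
conductivity. This is the content of the quenched invariance principle \cite{BB,MP}, and it was made
quantitative by Armstrong \& Dario \cite{AD} and Dario \& Gu \cite{DG}. A maximum, however, can be
decided by the least typical sites. The cluster contains {\it traps}: regions attached to the rest
through a long, thin pipe. A trap of resistance $t$ adds $t$ to the variance of the field and has a
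probability that is exponentially small in $t$. In the plane, the deepest traps in a box therefore
contribute a variance of order $\log N$, as does the homogenized medium.

\medskip

Abe \cite{Abe} determined the order of magnitude of the largest resistance and of the cover time for
all supercritical parameters. Schweiger \& Zeitouni \cite{SZ} proved that homogenization wins
the competition if the parameter $p$ is close enough to one: the maximum then behaves as on the full
lattice, down to its limit law. Their work leaves open what happens for the other supercritical
parameters, where to our knowledge even the leading order was unknown. In this paper we find the
leading order for all $p$. We show that the traps win on a large explicit interval of parameters, and
we identify the limit law whenever they do.

\medskip

Our analysis uses an estimate similar to that of Bella, Giunti \& Otto \cite{BGO}. They showed that the
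homogenization error of the Green's function is controlled {\it locally}, by a radius $r_*$ attached
to the points of interest. The medium may be arbitrarily bad inside this radius, because from far away
it is only seen through flux invariants. We apply a local estimate at the worst points of the cluster.
As \cite{BGO} concerns uniformly elliptic media, we take the corresponding estimate for percolation
from \cite{DG}. It implies that a trap, however complicated, is seen from outside through a
single number, which moreover cancels from the difference of two Green's functions. The problem then
splits into a large deviation problem for this number and a Gaussian problem with explicit covariances.

\medskip

The large deviation problem is delicate since a pipe can coil up and share its walls with itself, so
that its inner end is not accessible and two traps cannot be concatenated. The same obstacle is
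familiar from self-avoiding walks with attraction \cite{TJOW}. We cut a trap into tiles and rewire
many mirror images of them into one long pipe; the use of reflections for such purposes goes back to
Hammersley \& Welsh \cite{HW}. For the Gaussian problem we use the conditioning on a coarse field of
\cite{BDZ} and a truncated second moment as in \cite{Ber,BL1}. A transition of the same type occurs
for a branching random walk with independently perturbed leaves, see Bandyopadhyay \& Ghosh \cite{BG}.


\section{The setting and the open question}

Fix $p\in(\frac12,1)$. Under $\PP$, with expectation $\EE$, the edges of $\Z^2$ are independently open
($\omega_{xy}=1$) with probability $p$ and closed ($\omega_{xy}=0$) otherwise. We write $\CC$ for the
infinite open cluster, $B_r(x):=\{y\in\Z^2:|y-x|\le r\}$ and $B_r:=B_r(0)$. Open edges have unit
conductance, and
\[
\Delta u(x):=\sum_{y:|y-x|=1}\omega_{xy}\big(u(y)-u(x)\big).
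\]
For finite $U\subset\Z^2$, consider the sites of $U$ that are joined to $U^c$ by an open path. Let
$G_U$ be the Dirichlet Green's function of $-\Delta$ on these sites, extended by zero. It only depends
on the edges that meet $U$, and $G_U(x,x)$ is the effective resistance between $x$ and $U^c$ whenever
the latter is finite.

\medskip

Let $D:=(-1,1)^2$. For an open square $Q\subset D$ put $Q_N:=\{x\in\Z^2:\dist(x,(NQ)^c)\ge1\}$.
Given $\omega$, the Gaussian free field $h$ is the centered Gaussian field on $\CC$ with covariance
$G_N:=G_{D_N}$. We write $P$ and $E$ for probability and expectation at fixed $\omega$, and study
\[
M_N:=\max_{x\in\CC\cap D_N}h(x).
\]
The effective conductivity $a_h>0$, and the resulting variance $g$ per logarithmic scale, are
\begin{equation}\label{ah}
a_h:=\inf_\phi\EE\sum_{i=1,2}\omega_{0e_i}\big(e_1\cdot e_i+\phi(e_i)-\phi(0)\big)^2,
\qquad g:=\frac1{2\pi a_h},
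\end{equation}
where $\phi$ runs over the bounded stationary fields. The theorem of \cite{SZ} states that there is
$p_0<1$ such that for $p>p_0$ and almost every $\omega$, the variable
$M_N-\sqrt g\,(2\log N-\frac34\log\log N)$ converges in law to a randomly shifted Gumbel distribution.
The question is whether this holds for all $p>\frac12$, and if not, what replaces it.

\medskip

We also need some continuum objects. For $\xi\in Q$, let $\Gamma_Q(\cdot,\xi)$ be the harmonic function
in $Q$ with boundary values $\log|\cdot-\xi|$. Let $\Phi$ be the Gaussian free field in $D$ with covariance
$\Gamma_D(\xi',\xi)-\log|\xi'-\xi|$, and $\Phi^\eps$ its averages over circles of radius $\eps$. For
$0<\gamma<2$, the Liouville measure is given by the $L^1$-limit
\begin{equation}\label{lqg}
\mu_\gamma(A):=\lim_{\eps\downarrow0}\int_A\eps^{\frac{\gamma^2}2}e^{\gamma\Phi^\eps(\xi)}\,d\xi,
\qquad\mbox{with}\quad E\mu_\gamma(A)=\int_Ae^{\frac{\gamma^2}2\Gamma_D(\xi,\xi)}\,d\xi,
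\end{equation}
for Borel sets $A$ that are relatively compact in $D$, see \cite{DS,Ber}.


\section{Main results}

We start from the local control of the homogenization error, in the following form
\cite[Theorem 2]{DG}.

\begin{theorem}[Dario, Gu]\label{DG}
There are constants $C,\alpha>0$ and random radii $r_*(x)\ge1$ with
$\PP(r_*(x)>r)\le Ce^{-r^\alpha/C}$ such that the following holds almost surely. For each $x\in\CC$
there are a number $K(x)$ and a function $a_x$ on $\CC$ with $\Delta a_x=\delta_x$, $a_x(x)=0$ and
\begin{equation}\label{pot}
\big|a_x(y)-g\log|y-x|-K(x)\big|\le C|y-x|^{-\frac12}\quad\mbox{for }y\in\CC,\ |y-x|\ge r_*(x).
\end{equation}
\end{theorem}

In \cite{DG}, $g$ is expressed through the diffusivity $\bar\sigma^2=2a_h/\PP(0\in\CC)$. For
$x\notin\CC$ we set $K(x):=0$ and $r_*(x):=1$. By Lemma \ref{L} below,
\begin{equation}\label{disc}
G_{B_r(x)}(x,x)=g\log r+K(x)+O(r^{-\frac12})\quad\mbox{for }x\in\CC,\ r\ge r_*(x).
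\end{equation}
So $K$ is a stationary field that measures the resistance in excess of the homogenized one.
Our first result states that its tail has an exact exponential rate.

\begin{theorem}\label{T1}
For every $p\in(\frac12,1)$ the limit
$\kappa:=-\lim_{t\uparrow\infty}\frac1t\log\PP(K(0)\ge t)$ exists, and
\begin{equation}\label{snake}
0<\kappa\le\log\frac1{p(1-p)}.
\end{equation}
\end{theorem}

The two constants $a_h$ and $\kappa$ determine the maximum to leading order.

\begin{theorem}\label{T2}
For every $p\in(\frac12,1)$ and almost every $\omega$ we have $M_N/\log N\to m_*$ in $L^1(P)$, where
\begin{equation}\label{m}
m_*:=\begin{cases}
2\sqrt g&\mbox{if }\kappa\ge4\pi a_h,\\[2pt]
\sqrt{2/\kappa}\,\big(1+\frac{g\kappa}2\big)&\mbox{if }\kappa<4\pi a_h.
\end{cases}
\end{equation}
\end{theorem}

In the second case $m_*>2\sqrt g$. The maximum is then governed by deep traps placed at moderately
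high points of the homogenized field, and a subcritical Liouville measure replaces the critical one.

\begin{theorem}\label{T3}
Suppose that $\kappa<4\pi a_h$, and set $\theta:=\sqrt{2\kappa}$ and $\gamma:=\theta\sqrt g\in(0,2)$.
There is a deterministic sequence $m_N=(m_*+o(1))\log N$ such that for almost every $\omega$ and all
$u\in\mathbb{R}$
\[
\lim_{N\uparrow\infty}P(M_N\le m_N+u)=E\exp\big(-e^{-\theta u}\mu_\gamma(D)\big).
\]
\end{theorem}

By \cite{SZ} and Theorem \ref{T2}, the first case of (\ref{m}) holds for $p>p_0$. The second case
occurs as well, which answers the question of Section 2 in the negative.

\begin{corollary}\label{C1}
For $0.8\le p\le0.99999$ we have $\kappa<4\pi a_h$. In particular $m_*>2\sqrt g$, and Theorem \ref{T3}
applies.
\end{corollary}

We do not decide which case holds for the remaining $p\le p_0$. In the first case we only obtain the leading
order, and in the second case the sequence $m_N$ is defined implicitly, by (\ref{mN}) below.
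Theorem \ref{T2} also gives the constant in the cover time.

\begin{corollary}\label{C2}
Glue all sites of $\CC\setminus D_N$ into one vertex and erase the resulting loops. Let $\tau_N$ be the
number of steps that simple random walk on this graph, started at the glued vertex, needs to visit all
vertices. For every $p\in(\frac12,1)$ and almost every $\omega$,
\[
\frac{\tau_N}{(N\log N)^2}\to8m_*^2\,\PP(0\in\CC,\ \omega_{0e_1}=1)\quad\mbox{in probability}.
\]
\end{corollary}

Homogenization enters all proofs through the next lemma. Let $H_U(y,\cdot)$ be the exit distribution
from $U$ of simple random walk on $\CC$ started at $y$, and put
$\Gamma_U(y,x):=\sum_zH_U(y,z)\log|z-x|$. This number lies between $\log\dist(x,U^c)$ and
$\log(\diam U+1)$. Note that $K(x)$ only appears on the diagonal.

\begin{lemma}\label{L}
Let $U\subset U'$ be finite, $x,y\in\CC\cap U$ and $\rho:=\dist(x,U^c)\ge r_*(x)$. Then
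\begin{align}
G_U(x,x)&=g\Gamma_U(x,x)+K(x)+O(\rho^{-\frac12}),\label{G1}\\
G_U(y,x)&=g\Gamma_U(y,x)-g\log|y-x|+O(\rho^{-\frac12}+|y-x|^{-\frac12})
\quad\mbox{if }|y-x|\ge r_*(x),\label{G2}\\
(G_{U'}-G_U)(y,x)&=g(\Gamma_{U'}-\Gamma_U)(y,x)+O(\rho^{-\frac12}).\label{G3}
\end{align}
Moreover, almost surely, for every open square $Q\subset D$,
\begin{equation}\label{G4}
\Gamma_{Q_N}(y,x)=\log N+\Gamma_Q(\tfrac yN,\tfrac xN)+o(1)
\end{equation}
uniformly over $x,y\in\CC$ with $\frac xN,\frac yN$ in a compact subset of $Q$.
\end{lemma}


\section{Proofs}

Unless stated otherwise, $c,C>0$ only depend on $p$. {\it Dual clusters} are formed by the dual edges
that cross closed edges. We use four classical facts.
\begin{itemize}
\item[(P1)] The graph distance along open edges satisfies $\PP(l\le d_\omega(x,y)<\infty)\le Ce^{-cl}$
for $l\ge C|x-y|$, see \cite{AP,GM}.
\item[(P2)] A finite connected set $V\subset\Z^2$ is surrounded by a dual circuit that only crosses
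edges leaving $V$ \cite[Proposition 11.2]{Gr}. Its length is at least $\max\{\diam V,|V|^\frac12\}$.
\item[(P3)] The number of edges in the dual cluster of a given dual site has an exponential tail
\cite[Theorem 6.75]{Gr}. By (P2), so does the diameter of a finite open cluster.
\item[(P4)] The probability that some self-avoiding dual path of length $l$ with a given starting point
crosses fewer than $cl$ open edges is at most $Ce^{-cl}$ \cite[Proposition 5.8]{Ke}.
\end{itemize}

\medskip

{\sc Proof of Theorem \ref{T1}}. Put $q(t):=\PP(K(0)\ge t)$ and, for the time being,
\[
\kappa:=\limsup_{t\uparrow\infty}\Big(-\frac1t\log q(t)\Big).
\]
We have to show (\ref{snake}) and $q(t)\le e^{-\kappa t+o(t)}$. For a rectangle $T$ of sites,
$\omega|_T$ is the graph of open edges with both ends in $T$. The edges with exactly one end in $T$ are the
{\it terminals} of $T$. Their number is the {\it perimeter} of $T$, and their inner ends form $\partial T$.
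The proof has five steps, which we state before giving the arguments.

\step1 A criterion for bounding $\kappa$. Let $s>0$ and $I\ge0$. Suppose that for each large integer $M$
there are a rectangle $T_M$ of perimeter $O(M)$ and sites $x\in T_M$, $y\in\partial T_M$ such that, with
probability at least $e^{-IM^2-O(M)}$, the resistance between $x$ and $y$ in $\omega|_{T_M}$ is finite
and at least $sM^2-1$. Then $\kappa s\le I$. In particular, the upper bound in (\ref{snake}) holds.

\step2 Rewiring. A {\it tile} is a rectangle $T$ together with a {\it pattern}, which is a nonempty set of
disjoint pairs of its terminals. Let $E(T,s,n)$ be the following event for $\omega|_T$:
\begin{itemize}
\item the inner ends of each pair lie in one component, and different pairs lie in different components;
\item these components contain at most $n$ sites of $\partial T$ in total;
\item the resistances between the inner ends of the pairs add up to at least $s$.
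\end{itemize}
Consider a finite set $\mathcal T$ of tiles whose rectangles are distinct cells of a grid of congruent
rectangles of perimeter $\Pi$. Let $Q$ be the smallest rectangle that contains them. Suppose that each
terminal used in a pattern either leaves $Q$ or is also used in the pattern of the neighboring tile.
Then the pairs link up into paths and cycles, which we call {\it strands}. We say that $\mathcal T$ is a
{\it mosaic} if the strands form a connected graph, two strands being adjacent when they visit a common tile.
We claim that a mosaic with $\nu$ strands satisfies, for all $s_T,n_T\ge0$,
\begin{equation}\label{mosaic}
\prod_{T\in\mathcal T}\PP\big(E(T,s_T,n_T)\big)
\le\exp\Big(-\kappa\sum_Ts_T+C\sum_Tn_T+C\Pi\min\{\nu,|\mathcal T|\}\Big).
\end{equation}

\step3 Clusters of small volume. Fix $\Lambda\ge1$ and positive integers $k$ and $1/\eps$. Let
$F_t(\Lambda,\eps,k)$ be the event that $B_{\Lambda t}$ contains a family of at most $k$ distinct finite
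open clusters, each with a simple open path, such that the clusters have total volume at most
$\eps^3t^2/k$, the paths have total length at most $\Lambda t$, and the resistances between the two ends of
the paths add up to at least $(1-\eps)t$. Then
\begin{equation}\label{small}
\PP\big(F_t(\Lambda,\eps,k)\big)\le\exp\big(-\kappa t+C\Lambda\eps t+o(t)\big).
\end{equation}

\step4 Confinement of a trap. Let $L:=t^{3/\alpha}$, $v:=G_{B_L}(\cdot,0)$ and $V_s:=\{v>s\}$. For fixed
$\Lambda>0$ and large $t$, outside an event of probability at most $e^{-c\Lambda t}$,
\begin{equation}\label{conf}
K(0)\ge t\quad\mbox{implies}\quad v(0)\ge t\ \mbox{ and }\ V_{C\log t}\subset B_{\Lambda t}.
\end{equation}
Moreover $\kappa>0$.

\step5 Conclusion. We slice a trap along level sets of $v$, drop the bulkiest pieces, and apply Step 3.

\argu1 Close all terminals of $T_M$ except for one at $y$, which we open. Open the ring of sites around
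$T_M$, and require that it is connected to infinity. This is independent of $\omega|_{T_M}$ and has
probability at least $e^{-O(M)}$. Then $x\in\CC$, and $G_{B_L(x)}(x,x)\ge sM^2-1$ for
$L:=M^{2+3/\alpha}$ by the series law. By (\ref{disc}) and stationarity,
\[
q(sM^2-C\log M)\ge e^{-IM^2-O(M)}-\PP(r_*(x)>L).
\]
The last term is at most $Ce^{-M^3/C}$. As $q$ is monotone, we get $\kappa s\le I$. For (\ref{snake}),
take a square of $M^2$ sites, open a Hamiltonian path that starts in a corner, and close the other
$(M-1)^2$ edges.

\argu2 We may assume that $\sum_Ts_T>0$ and that the events are nonempty, so that the pattern of $T$ has
at most $n_T$ pairs. Choose at most $\min\{\nu+1,|\mathcal T|\}$ tiles, called {\it active}, such that the
strands are already connected through active tiles, one active tile touches the left side of $Q$, and one
touches the right side. We now build a deterministic system of {\it wires}, that is, of lattice paths outside
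the tiles.

\medskip

Pull the grid apart so that each cell is surrounded by six rings of new sites, ring $j$ consisting of the
sites at $\ell^\infty$-distance $j$ from the cell. This turns $Q$ into a rectangle $Q'$. Prolong each
terminal of each pattern to a straight wire through the six rings, a {\it spoke}. Two spokes that stem from
a common terminal face each other, and we join them by an edge. At the chosen leftmost active tile, take the
upper left corner of ring 2 and the site below it. Join them by an edge and attach to each a spoke running
to the left. This extra wire meets no other spoke. Do the same on the right at the chosen rightmost active tile.

\medskip

Arrange $M\times M$ copies of $Q'$ in a large rectangle, neighboring copies being mirror images of each
other, and join the spokes that face each other. Surround the large rectangle by seven more rings, and call
the result $T_M$. Prolong the spokes that leave the large rectangle up to ring 7. Their number is even, and
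we join them in consecutive pairs along ring 7. If each pair of a pattern is regarded as connected inside its
tile, the wires now form disjoint cycles.

\medskip

We merge these cycles. Around a copy of an active tile, number the spokes $1,\ldots,m$ in cyclic order. For
$1\le i<m$ let $j=3$ if $i$ is odd and $j=5$ if $i$ is even. The {\it switch} $i$ removes from the spokes
$i$ and $i+1$ their edges between rings $j$ and $j+1$, and adds the two arcs of these rings that lead from
spoke $i$ to spoke $i+1$. Different switches involve disjoint sets of sites. Define switches around the
large rectangle in the same way. Go through all switches, and perform one exactly if its two removed edges
currently lie on different cycles. It then merges these two cycles into one. In the end, all strands and extra wires
in one copy of $Q'$ lie on the same cycle, by the choice of the active tiles. The extra wires connect each
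copy to its horizontal neighbors, and each row of copies to the outer rings. Hence a single cycle remains.
Remove one of its edges in the outermost ring, and call the ends of this edge $x$ and $y$.

\medskip

Set $J:=\sum_Tn_T+\Pi\min\{\nu,|\mathcal T|\}$. The wires have at most $CJM^2+O(M)$ edges. Require that in
each copy of each tile the (reflected) event $E(T,s_T,n_T)$ holds, which has probability
$\prod_T\PP(E(T,s_T,n_T))^{M^2}$. Among the edges of $T_M$ that are not inside a copy of a tile, open those
of the wires, and close all others that touch a wire or a component of a pair. Given the configuration in
the tiles, this prescribes at most $CJM^2+O(M)$ edges. The component of $x$ in $\omega|_{T_M}$ then
consists of the wires and the components of the pairs, connected in series. So the resistance between $x$
and $y$ is finite and at least $M^2\sum_Ts_T$, and Step 1 yields (\ref{mosaic}).

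\argu3 Here $O(1)$ may depend on $\Lambda,\eps,k$. Let $r:=\lceil\eps^2t/k\rceil$. Consider a coarse grid of
squares of side $r/\eps$, subdivided into a fine grid of squares of side $r$. On $F_t(\Lambda,\eps,k)$,
averaging over all shifts and using Markov's inequality, we find a shift of the grids for which
\begin{itemize}
\item at most $4\Lambda t/r=O(1)$ edges of the paths cross the fine grid,
\item at most $4\eps\Lambda t/r$ edges of the paths cross the coarse grid,
\item at most $16\eps t$ sites of the clusters lie on boundaries of fine squares.
\end{itemize}
A coarse square that contains an end of a path is not subdivided by the fine grid. We cut it instead by one
vertical line next to each such end. This produces at most $4k$ {\it large} rectangles, of total perimeter
at most $C\eps t$, with all ends on their boundaries. The fine squares in the other coarse squares are called
{\it small}.

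\medskip

Consider the components of $\omega|_T$ for all large and small $T$. We erase loops from each path at the
level of these components: start in the component of the first site, leave it through the edge of the path
that follows the last visit to it, and repeat. This gives a chain of distinct components, linked by edges of
the path, each with an entrance and an exit site. In a small square, the entering and the exiting edge of a
component form a pair of the pattern. In a large rectangle we drop the components whose entrance and exit
coincide, and for each of the others we pair a terminal at the entrance with a terminal at the exit.
Rectangles without pairs are ignored. The number of links is at most $C\eps t$. By the series law and
Rayleigh monotonicity, the events $E(T,s_T,n_T)$ thus hold for some integers $s_T,n_T\le|T|$ with
\[
\sum_Ts_T\ge(1-C\eps)t,\qquad\sum_Tn_T\le C\eps t.
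\]

Each large tile is a mosaic by itself. Inside one of the other coarse squares, the pairs link up into strands
whose ends leave that square. Group these strands into the classes that are connected through common tiles.
The classes occupy disjoint sets of tiles, and each forms a mosaic. Every strand has its own entering edge, so
there are at most $4\eps\Lambda t/r$ of these strands altogether. Hence the terms $\Pi\min\{\nu,|\mathcal T|\}$
add up to at most $C\Lambda\eps t$. By independence and (\ref{mosaic}), each choice of tiles and of
$(s_T,n_T)$ has probability at most $\exp(-\kappa t+C\Lambda\eps t)$.

\medskip

It remains to count the choices. There are $t^{O(1)}$ possibilities for the shift, the cuts, the small tiles
and the integers $s_T,n_T$. Pairs that lie in different components of a rectangle do not interlace along its
boundary. So the pattern of a large tile is determined by saying, for each terminal, whether it is unused,
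opens a pair or closes a pair. This gives at most $3^{C\eps t}$ possibilities, and (\ref{small}) follows.

\argu4 We discard the event $r_*(0)>L$. By (P4) we may also assume that every dual circuit around $0$ of
length $l\ge\Lambda t$ crosses at least $cl$ open edges. Let $K(0)\ge t$. Then $0\in\CC$, and $v(0)\ge t$ by
(\ref{disc}). We use the classical level set argument, cf.\ \cite{BK}. For $0\le s<v(0)$ the set $V_s$ contains
$0$ and is connected, by the maximum principle. Let $e(s)$ be the number of open edges that leave it. These
edges carry nonnegative currents of sum one, so $|\nabla v|\le1$ on open edges. For $0\le s<s'\le v(0)$ let
$\tilde v:=\min\{\max\{v,s\},s'\}$. Summing over open edges, we have
\begin{equation}\label{coarea}
\sum|\nabla\tilde v|^2\le\sum\nabla\tilde v\,\nabla v=s'-s,\qquad
\int_s^{s'}e=\sum|\nabla\tilde v|\le2\big(|V_s|(s'-s)\big)^\frac12 .
\end{equation}
If $\diam V_{s'}\ge\Lambda t$, then (P2) gives $e\ge c|V_{s'}|^\frac12$ on $[s,s']$. For $s'=s+8/c^2$ we
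infer $|V_{s'}|\le\frac12|V_s|$. Since $|V_0|\le CL^2$, this can happen at most $C\log t$ times in a row, which
proves (\ref{conf}).

\medskip

If (\ref{conf}) holds and $K(0)\ge t$, some $z\in\CC\cap B_{\Lambda t+1}$ has $v(z)\le C\log t$, and hence
$d_\omega(0,z)\ge t/2$. For a small constant $\Lambda$, (P1) gives $q(t)\le Ce^{-ct}$, so $\kappa>0$.

\argu5 We fix large constants $\Lambda\le\Lambda'$ that only depend on $p$. Given $\eps$, choose integers $k_0$
and $J$ with $\sum_{k\le k_0}\frac1k\ge\Lambda'^2\eps^{-3}$ and $(2k_0+4)/J\le\eps$. Constants in
$O(\cdot)$ may depend on all of these. Suppose that $K(0)\ge t$ and that (\ref{conf}) holds.

\medskip

By (\ref{coarea}), for $1\le j<J$ there is $s_j\in(jt/J,(j+1)t/J)$ with $e(s_j)=O(\sqrt t)$. Let $\Sigma$ be
the set of open edges that leave one of the sets $V_{s_j}$, and let $\omega'$ arise from $\omega$ by closing
$\Sigma$. Take a simple $\omega$-open path from $0$, stopped when it leaves $V_{s_1}$, and erase its loops at
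the level of the clusters of $\omega'$. We obtain a chain of distinct finite $\omega'$-clusters
$H_1,\ldots,H_l\subset V_{s_1}$ with entrances $x_i$ and exits $y_i$. Each $H_i$ is left through an edge of
$\Sigma$, so $l=O(\sqrt t)$.

\medskip

Let $j\le J-2$ and $\delta_j:=s_{j+1}-s_j>4$. Let $H_i$ be the successor of the last member of the chain that
lies in $V_{s_{j+1}}$. Since $|\nabla v|\le1$, it exists, lies in $V_{s_j}\setminus V_{s_{j+1}}$, and has
$v(x_i)\ge s_{j+1}-1$. Its exiting edge must leave $V_{s_j}$, so $v(y_i)\le s_j+1$. By (\ref{coarea}), the
energy of $v$ in $H_i$ is at most $\delta_j$. So the resistance between $x_i$ and $y_i$ in $H_i$ is at least
$(\delta_j-2)^2/\delta_j\ge\delta_j-4$. We have $\delta_j\le2t/J$ and $\sum_j\delta_j\ge t-3t/J$. Therefore,
for large $t$,
\begin{equation}\label{robust}
\mbox{after dropping at most $k_0$ of the $H_i$, the others have total resistance}\ge(1-\eps)t.
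\end{equation}

Let $\omega''$ arise from $\omega'$ by reopening the $l-1$ links of the chain. We single out two bad events.
The first is that two sites of $B_{\Lambda t}$ have a finite graph distance larger than $\Lambda't$. By (P1) it
has probability at most $e^{-c\Lambda't}$ for large $t$ if $\Lambda'\ge C\Lambda$. The second is that $B_{\Lambda t}$ contains
$O(\sqrt t)$ distinct finite clusters $H$ with $\sum|H|^\frac12>\Lambda't$. A dual edge belongs to at most two
of their circuits from (P2), so there are then $O(\sqrt t)$ dual sites whose dual clusters together have at least
$\Lambda't/2$ edges. Exploring the clusters of given sites one after the other, their total size is
stochastically dominated by a sum of independent cluster sizes. By (P3) and a union bound over the sites, the
second event has probability at most $e^{-c\Lambda't+o(t)}$.

\medskip

Suppose that $\omega''$ is not in the first and $\omega'$ is not in the second bad event. Let
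$d_1\ge d_2\ge\ldots$ be the numbers $|H_i|^\frac12$ in decreasing order, continued by zeros. Since
$\sum_kd_k\le\Lambda't$, some $k\le k_0$ has $kd_k\le\eps^3t/\Lambda'$. Drop the $k-1$ largest clusters. The
others have total volume at most $d_k\Lambda't\le\eps^3t^2/k$ and form at most $k$ runs of consecutive members
of the chain. Reopen in $\omega'$ the links inside these runs. The resulting configuration lies in
$F_t(\Lambda',\eps,k)$, by (\ref{robust}); as paths we take the pieces of a shortest $\omega''$-path from $x_1$
to $y_l$.

\medskip

In all cases, changing $O(\sqrt t)$ edges in $B_{\Lambda t+1}$ moves $\omega$ into one of the bad events or into
some $F_t(\Lambda',\eps,k)$ with $k\le k_0$. Allowing such changes increases a probability by a factor of at most
$t^{O(\sqrt t)}=e^{o(t)}$. With Steps 3 and 4 we get
\[
q(t)\le e^{-c\Lambda t}+e^{o(t)}\big(e^{-c\Lambda't}+e^{-\kappa t+C\Lambda'\eps t}\big).
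\]
As $\kappa<\infty$, we may take $c\Lambda\ge\kappa$. Letting $\eps\downarrow0$ finishes the proof.

\bigskip

{\sc Proof of Theorem \ref{T2}}. From now on $n:=\log N$ and $\ell:=\lceil\log_2N\rceil^{2+2/\alpha}$. Call a
site $x$ {\it exceptional} if $r_*(x)>\ell$, or if $x\notin\CC$ is connected to $B_\ell(x)^c$. By Theorem
\ref{DG} and (P3), this has probability at most $N^{-10}$ for large $N$. We restrict to $\omega$ for which
$B_{4N}$ contains no exceptional site for large $N$, and for which
\begin{equation}\label{as}
\max_{B_{4N}}K\le\Big(\frac2\kappa+o(1)\Big)n,\qquad
\sum_{x\in B_{4N}}e^{\lambda K(x)}=O(N^2)\quad\mbox{for }0<\lambda<\kappa.
\end{equation}
All of this holds almost surely, by Theorem \ref{T1}, the Borel--Cantelli lemma and the ergodic theorem.
Since $D_N\subset B_{3N}(x)$ for $x\in D_N$, (\ref{disc}) gives
\begin{equation}\label{var}
G_N(x,x)\le gn+K(x)+C\le Cn.
\end{equation}
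By Gaussian concentration, $M_N$ has variance $O(n)$, so it suffices to compute $EM_N$.

\medskip

For $0<\vartheta<\sqrt{2\kappa}$, Jensen's inequality, (\ref{as}) and (\ref{var}) yield
\[
EM_N\le\frac1\vartheta\log\sum_{x\in\CC\cap D_N}e^{\frac{\vartheta^2}2G_N(x,x)}
\le\Big(\frac2\vartheta+\frac{g\vartheta}2\Big)n+O(1).
\]
The infimum of the bracket over these $\vartheta$ is $m_*$.

\medskip

For the lower bound fix $\beta\in(0,1)$ and $0<\tau<2\beta/\kappa$. Place $L\times L$ squares of side $N^\beta$
in $[-\frac N2,\frac N2]^2$, where $L:=\lfloor N^{1-\beta}\rfloor$. The middle third of each square contains
$N^{2\beta-o(1)}$ sites $x$ at mutual distance larger than $3\ell$. The events
$G_{B_\ell(x)}(x,x)\ge\tau n+g\log\ell+1$ are independent, and by Theorem \ref{T1} and (\ref{disc}) they have
probability at least $N^{-\kappa\tau-o(1)}$. So almost surely, for large $N$, the middle third of each square
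$i\in\{1,\ldots,L\}^2$ contains a site $x_i\in\CC$ with $K(x_i)\ge\tau n$. By (\ref{G1}) and (\ref{G2}),
\[
E\big(h(x_i)-h(x_j)\big)^2\ge2g\log|i-j|+2(g\beta+\tau)n-C\quad\mbox{for }i\ne j.
\]
The free field $\bar h$ on the full lattice box $\{1,\ldots,L\}^2$ satisfies
$E(\bar h(i)-\bar h(j))^2\le\frac1\pi\log|i-j|+C$, and $E\max\bar h=(\sqrt{2/\pi}+o(1))\log L$ by \cite{BDG}.
Let $0<g'<\frac{g+\tau}{1-\beta}$. For large $N$, the increments of $h(x_i)$ have larger variance than those of
$\sqrt{2\pi g'}\,\bar h$: both bounds are affine in $\log|i-j|\in[0,(1-\beta)n+1]$, and it suffices to compare
them at the endpoints. The Sudakov--Fernique inequality gives $\liminf EM_N/n\ge2\sqrt{g'}(1-\beta)$, and thus
\[
\liminf_{N\uparrow\infty}\frac{EM_N}n\ge\sup_{0<\beta<1}2\sqrt{(1-\beta)\Big(g+\frac{2\beta}\kappa\Big)}=m_*,
\]
the optimal value being $\beta=\max\{\frac12-\frac{g\kappa}4,0\}$.

\bigskip

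{\sc Proof of Theorem \ref{T3}}. We keep the notation of the last proof, and note that
\begin{equation}\label{id}
\theta m_*=2+\tfrac12g\theta^2,\qquad m_*^2>g+\tfrac2\kappa .
\end{equation}
For $U\subset D_N$, let $\FF_U$ be generated by $h$ outside $U$, and $\varphi^U:=E[h|\FF_U]$. By the Markov
property, $h-\varphi^U$ is independent of $\FF_U$ and has covariance $G_U$, while $\varphi^U$ has covariance
$G_N-G_U$. We separate the traps from the rest at the intermediate scale $b$, and set
\[
b:=e^{\sqrt n},\qquad\sigma^2:=g\log\frac Nb,\qquad\zeta_x:=\varphi^{B_b(x)}(x).
\]
Let $\zeta$ denote a centered Gaussian variable of variance $\sigma^2$. For $x\in\CC\cap D_N$ let
\[
A_x(s):=\big\{h(x)>s\mbox{ and }h(x)\ge h(y)\mbox{ for all }y\in\CC\cap B_{3\ell}(x)\big\}.
\]
For $s>0$, we have $M_N\le s$ if and only if none of these events occurs. Let $f_x(s)$ be the probability of
the same event for the field with covariance $G_{B_b(x)}$, where $\CC$ is replaced by the set of sites
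connected to $B_b(x)^c$; put $f_x:=0$ if $x$ is not such a site. In the absence of exceptional sites the
replacement has no effect. The function $f_x$ is nonincreasing and only depends on the edges that meet $B_b(x)$.
We again state the steps first.

\step1 A trap only feels one number from outside. If $B_b(x)\subset D_N$, then outside an event of
$P$-probability at most $N^{-10}$, uniformly in $x$ and $s$,
\begin{equation}\label{loc}
P\big(A_x(s)\,|\,\FF_{B_b(x)}\big)=(1+o(1))f_x(s-\zeta_x)+O(N^{-10}).
\end{equation}

\step2 Centering. Let $c_0:=\frac1{10}$. There is a deterministic $m_N=(m_*+o(1))n$ with
\begin{equation}\label{mN}
N^2\,\EE Ef_0(m_N-\zeta)=c_0.
\end{equation}
Almost surely, uniformly over the lattice squares $S\subset B_{3N}$ of side $\lceil N^{0.9}\rceil$,
\begin{equation}\label{equi}
\sum_{x\in S}Ef_x(m_N-\zeta)=(c_0+o(1))\frac{|S|}{N^2}.
\end{equation}

\step3 First moments. Fix $u$ and write $A_x:=A_x(m_N+u)$. Let $\delta>0$ be small and $j$ large. Divide $D$
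into $4^j$ equal open squares $Q$. Write $Q^\delta$ for the closed concentric square shrunk by the factor
$1-\delta$, and put
\[
W:=D^\delta\cap\bigcup_QQ^\delta,\qquad\FF:=\FF_{\bigcup Q_N},\qquad
X_Q:=\#\big\{x\in\CC:\tfrac xN\in W\cap Q,\ A_x\mbox{ occurs}\big\}.
\]
Then, with a constant that does not depend on $\delta$ and $j$,
\begin{equation}\label{out}
\limsup_{N\uparrow\infty}\sum_{x/N\notin W}P(A_x)\le C(u)\delta.
\end{equation}
Decompose $\Phi$ into independent free fields in the squares $Q$ and an independent part $\Phi_j$ that is
harmonic in each $Q$. Then, jointly in law as $N\uparrow\infty$,
\begin{equation}\label{int}
E[X_Q|\FF]\to\lambda_Q:=c_0e^{-\theta u}\int_{W\cap Q}e^{\gamma\Phi_j(\xi)+\frac{\gamma^2}2\Gamma_Q(\xi,\xi)}\,d\xi.
\end{equation}

\step4 High local maxima are far apart:
\begin{equation}\label{sec}
\lim_{j\uparrow\infty}\limsup_{N\uparrow\infty}\sum_QE\big[X_Q-1_{X_Q\ge1}\big]=0.
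\end{equation}

\step5 Conclusion.

\argu1 Write $\varphi:=\varphi^{B_b(x)}$ and $I:=\CC\cap B_{3\ell}(x)$. By (\ref{G3}) and the definition of
$\Gamma$, the covariance $(G_N-G_{B_b(x)})(y,y')$ with $y\in I$ varies by $O(\ell/b+b^{-\frac12})=O(b^{-\frac12})$
as $y'$ runs through $I$. Hence $\varphi(y)-\varphi(x)$ has variance $O(b^{-\frac12})$ for $y\in I$, however deep
the trap is. Outside an event of probability $N^{-10}$ we thus have $|\varphi-\zeta_x|\le b^{-\frac18}$ on $I$.
Then $(\varphi-\zeta_x)1_I$ has Dirichlet energy $\eps^2\le C\ell^2b^{-\frac14}\le n^{-4}$. Adding this function
to $h-\varphi$ changes its law by the density $\exp(\eps Z-\eps^2/2)$, where $Z$ is standard Gaussian. The
density is $1+O(1/n)$ on $\{|Z|\le n\}$, and the complement has probability at most $N^{-10}$ under both laws.
This is (\ref{loc}).

\argu2 For a small $\eps>0$ put
\[
\bar w_x:=\exp\Big(-\frac{(m_*-\eps)^2n^2}{2(\sigma^2+G_{B_b(x)}(x,x))}\Big).
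\]
Unless $x$ is exceptional, $\sigma^2+G_{B_b(x)}(x,x)\le gn+K(x)+1$. By Theorem \ref{T1} we obtain for
$0<\vartheta<\theta$
\begin{equation}\label{cher}
\EE Ef_0(s-\zeta)\le C_\vartheta N^{\frac12g\vartheta^2}e^{-\vartheta s}+N^{-10},
\end{equation}
and the same bound, with $s=(m_*-\eps)n$, for $\EE\bar w_0$. By (\ref{id}) we can fix $\eps$ so small that, for
large $N$, $\EE\bar w_0\le N^{-1.95}$, and that $\bar w_x>N^{-\frac12}$ forces $x$ to be exceptional or
$K(x)\ge(\frac2\kappa+c)n$. So $\PP(\bar w_0>N^{-\frac12})=o(N^{-2})$, and by (\ref{as}) there is no such site in
$B_{4N}$ for large $N$.

\medskip

Let $0\le v_x\le\bar w_x$ be a stationary field such that $v_x$ only depends on the edges that meet $B_b(x)$. The
variables $v_x1_{\bar w_x\le N^{-1/2}}$, $x\in S$, are bounded by $N^{-\frac12}$, their variances add up to at most
$CN^{-0.65}$, and they split into $O(b^2)=N^{o(1)}$ families of independent variables. By Bernstein's inequality,
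their sum deviates from its mean by more than $N^{-0.3}$ with probability at most $\exp(-N^{0.04})$. Hence almost
surely, uniformly in $S$,
\begin{equation}\label{conc}
\sum_{x\in S}v_x=|S|\,\EE v_0+o(N^{-0.2}).
\end{equation}

By (\ref{var}) and (\ref{disc}), $P(h(x)>s)\le\bar w_x$ for $s\ge(m_*-\frac\eps2)n$. The sites of $D_N$ with
$B_b(x)\not\subset D_N$ are covered by $O(N^{0.1})$ squares $S$. So (\ref{conc}) for $v=\bar w$ gives, for such $s$,
\begin{equation}\label{layer}
\sum_{x:B_b(x)\not\subset D_N}P(A_x(s))=O(N^{-0.05}).
\end{equation}
For the other sites, $\zeta_x$ has variance at most $\sigma^2+C_1$. An independent centered Gaussian variable is
nonnegative with probability at least $\frac12$, so by (\ref{loc}) and the monotonicity of $f_x$,
\begin{equation}\label{mono}
P(A_x(s))\le(2+o(1))Ef_x(s-\zeta-\sqrt{C_1}Z)+O(N^{-10}),
\end{equation}
where $Z$ is standard Gaussian and independent of $\zeta$.

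\medskip

Take $s=(m_*-\eps')n$ with $0<\eps'\le\frac\eps2$. Then $P(M_N>s)\to1$ by Theorem \ref{T2}. From (\ref{layer}) and
(\ref{mono}) we deduce $\liminf\sum_{x\in D_N}Ef_x((m_*-2\eps')n-\zeta)\ge\frac12$ almost surely. By Fatou's lemma,
\[
\liminf_{N\uparrow\infty}N^2\,\EE Ef_0\big((m_*-2\eps')n-\zeta\big)\ge\tfrac18>c_0.
\]
At the level $(m_*+\eps')n$ the same expression tends to zero, by (\ref{cher}) and (\ref{id}). As it is continuous
and monotone in the level, we find $m_N$. Finally, (\ref{equi}) is (\ref{conc}) for $v_x=Ef_x(m_N-\zeta)$.

\argu3 We first show that only values $\zeta_x\approx\theta\sigma^2$ matter. Let $\zeta^{s,\tau}$ be Gaussian with
mean $s$ and variance $\sigma^2+\tau$, and let $\varrho_{s,\tau}$ be its density. For $\eta>0$ and positive
$\vartheta\in(\theta-\frac\eta2,\theta)$ we use $f_x(s')\le\exp(-\vartheta s'+\frac{\vartheta^2}2G_{B_b(x)}(x,x))$
and (\ref{as}). For any fixed $R$ this gives
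\begin{equation}\label{window}
\sum_{x\in D_N}\sup_{|s|,|\tau|\le R}E\Big[f_x(m_N-\zeta^{s,\tau});\,\big|\zeta^{s,\tau}/\sigma^2-\theta\big|>\eta\Big]
\le N^{2-\vartheta m_*+\frac12g\vartheta^2-\frac18g\eta^2+o(1)}.
\end{equation}
By (\ref{id}), the exponent is negative for $\vartheta$ close to $\theta$. So there is a sequence
$\eta_N\downarrow0$, possibly depending on $\omega$, such that the l.\ h.\ s.\ with $\eta=\eta_N$ tends to zero for
every $R$. We put
\[
F_x(z):=f_x(m_N-z)1_{|z/\sigma^2-\theta|\le\eta_N},\qquad w_x:=EF_x(\zeta).
\]
By (\ref{equi}) and (\ref{window}), $\sum_{x\in D_N}w_x\delta_{x/N}$ converges weakly to $c_0$ times the Lebesgue
measure on $D$. Completing the square, we find with $\beta:=z/\sigma^2$
\begin{equation}\label{ratio}
\frac{\varrho_{s,\tau}(z)}{\varrho_{0,0}(z)}=\frac\sigma{\sqrt{\sigma^2+\tau}}
\exp\Big(\beta s+\frac{\beta^2\tau}2-\frac{(s+\beta\tau)^2}{2(\sigma^2+\tau)}\Big).
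\end{equation}
For bounded $\tau$, the expectation $EF_x(\zeta^{s,\tau})$ is therefore $O(e^{C|s|}w_x)$, and it equals
$(e^{\theta s+\theta^2\tau/2}+o(1))w_x$ if $s$ is bounded as well. Together with (\ref{layer}), (\ref{mono}) and
$|D\setminus W|\le C\delta$, this proves (\ref{out}).

\medskip

Let $\frac xN\in W\cap Q$ and $\varphi:=E[h|\FF]$. Given $\FF$, the variable $\zeta_x$ is Gaussian with mean
$\varphi(x)$. By (\ref{G3}) and (\ref{G4}), its variance is $\sigma^2+g\Gamma_Q(\frac xN,\frac xN)+o(1)$. By
(\ref{G2})--(\ref{G4}), the covariance of $\varphi$ converges uniformly on $W\times W$ to that of $\sqrt g\,\Phi_j$,
which is continuous there. Using (\ref{loc}), (\ref{window}), (\ref{ratio}) and dominated convergence, we get
\[
E[X_Q|\FF]=\sum_{x/N\in W\cap Q}w_x\,e^{\theta(\varphi(x)-u)+\frac{\gamma^2}2\Gamma_Q(\frac xN,\frac xN)}+o(1)
\quad\mbox{in }L^1(P).
\]
Partition $W$ into finitely many rectangles, and in each of them replace $\varphi$ by its value at one site.
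The resulting sums converge jointly in law to Riemann sums for the integrals in (\ref{int}). By the uniform
convergence of the covariance, the $L^1$-error of the replacement is small for large $N$ if the rectangles are
small. This proves (\ref{int}).

\argu4 Here constants may depend on $\delta$ and $u$, but not on $j$. As $g\theta^2<4$, we can fix $\eta>0$ with
$\frac12g(\theta+\eta)^2=2-c_1$ for some $c_1>0$. Let $k_0:=\lfloor j\log2\rfloor-3$. For $\frac xN\in W$ and integers
$k\ge k_0$ with $Ne^{-k}\ge b$, let $\varphi_k(x):=\varphi^U(x)$, where $U=B_{Ne^{-k}}(x)$. This variable is
$\FF_{B_b(x)}$-measurable, and by (\ref{G3}) its variance is $gk+O(1)$. Set
\[
A_x':=A_x\cap\big\{|(\zeta_x-u)/\sigma^2-\theta|\le\eta_N\big\}
\cap\big\{\varphi_k(x)\le g(\theta+\eta)k\mbox{ for all such }k\big\}.
\]
The covariance of $\varphi_k(x)$ and $\zeta_x$ equals the variance of $\varphi_k(x)$. So given a value of $\zeta_x$ in
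the second event, $\varphi_k(x)$ has mean at most $g(\theta+\frac\eta2)k$ and variance at most $gk+O(1)$, for large $j$
and $N$. With (\ref{loc}), (\ref{window}) and (\ref{ratio}) we obtain
\begin{equation}\label{trunc}
\limsup_{N\uparrow\infty}\sum_{x/N\in W}P(A_x\setminus A'_x)\le Ce^{-ck_0}.
\end{equation}
Define $X'_Q$ like $X_Q$, with the events $A'_x$. Since $X_Q-1_{X_Q\ge1}\le X_Q-X'_Q+X'_Q(X'_Q-1)$, it remains to sum
$P(A'_x\cap A'_y)$ over distinct $x,y$ that belong to the same $Q$. Ties have probability zero, so we may assume
$|x-y|>3\ell$. Let $k$ be the largest integer with $Ne^{-k}\ge4\max\{|x-y|,b\}$. Then $k\ge k_0$.

\medskip

First let $|x-y|\ge N^{0.9}$. Given the field outside $B_b(x)\cup B_b(y)$, the events $A_x$ and $A_y$ are independent,
so (\ref{loc}) gives
\[
P(A'_x\cap A'_y)\le2E\big[F_x(\zeta_x-u)F_y(\zeta_y-u);\,\varphi_k(x)\le g(\theta+\eta)k\big]+O(N^{-10}).
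\]
Now condition on the field outside the two discs of radius $\frac13|x-y|$ around $x$ and $y$. This fixes $\varphi_k(x)$
and makes $\zeta_x,\zeta_y$ independent, with means that we call $s_x,s_y$ and with variances
$\sigma^2-gk+O(1)\ge\frac12\sigma^2$. By (\ref{ratio}) and Fubini's theorem, the last expectation is at most
\[
Cw_xw_y\sup_{|\beta-\theta|,|\beta'-\theta|\le\eta_N}
E\exp\Big(\beta s_x+\beta's_y-\tfrac12(\beta^2+\beta'^2)gk+\beta'\big(g(\theta+\eta)k-\varphi_k(x)\big)\Big).
\]
By Lemma \ref{L}, all variances and covariances of $s_x,s_y,\varphi_k(x)$ equal $gk+O(1)$. So the exponent has variance
$\beta^2gk+O(1)$, and the expectation is at most $C\exp(gk(\beta'(\theta+\eta)-\frac12\beta'^2))\le Ce^{(2-c_1)k}$. For
given $x$ and $k$, the weights $w_y$ add up to at most $Ce^{-2k}$, by (\ref{equi}). These pairs thus contribute at most
$Ce^{-c_1k_0}+o(1)$.

\medskip

Next let $3\ell<|x-y|<N^{0.9}$. By Lemma \ref{L} we have $G_N(x,y)=gk+o(n)$, and $\varphi_k(x)$ has covariance $gk+O(1)$
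with $h(x)$ and with $h(y)$. So $h(x)+h(y)-\varphi_k(x)$ has variance $2gn+K(x)+K(y)-gk+o(n)$. On $A'_x\cap A'_y$ it exceeds
$2(m_N+u)-g(\theta+\eta)k$. The exponential Chebyshev inequality with a parameter $\vartheta<\theta$ close to $\theta$,
and (\ref{id}), give
\[
P(A'_x\cap A'_y)\le N^{-4+\frac{c_1}{20}}\Big(\frac N{|x-y|}\Big)^{2-c_1}e^{\lambda(K(x)+K(y))}
\le N^{-2-\frac{c_1}{20}}\,\frac{e^{\lambda(K(x)+K(y))}}{|x-y|^2},
\]
where $\lambda:=\frac12\vartheta^2<\kappa$. These pairs therefore contribute $o(1)$, provided that almost surely
\begin{equation}\label{pairs}
\sum_{x,y\in D_N,\ |x-y|>3\ell}\frac{e^{\lambda(K(x)+K(y))}}{|x-y|^2}\le N^{2+o(1)}.
\end{equation}
To see this, let $\tilde K(x):=\min\{G_{B_\ell(x)}(x,x),3n/\kappa\}$. By (\ref{disc}) and (\ref{as}), $K\le\tilde K$ on
$D_N$ for large $N$, and $\EE e^{\lambda\tilde K(0)}\le C_\lambda\ell^{g\lambda}+N^{3-10}=N^{o(1)}$. The variables
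$\tilde K(x)$ and $\tilde K(y)$ are independent for $|x-y|>3\ell$. So the sum with $\tilde K$ in place of $K$ has
expectation at most $N^{2+o(1)}$. Markov's inequality and the Borel--Cantelli lemma give (\ref{pairs}) along the powers of
two. This suffices, since $\ell$ is constant for $2^{i-1}<N\le2^i$. Together with (\ref{trunc}), we obtain (\ref{sec}).

\argu5 Given $\FF$, the variables $X_Q$ are independent. Put $p_Q:=P(X_Q\ge1|\FF)$ and $\lambda^N_Q:=E[X_Q|\FF]$. For
$0<\eps\le1$ we have
\[
\Big|\prod_Q(1-p_Q)-e^{-\sum_Q\lambda^N_Q}\Big|
\le\sum_Q(\lambda^N_Q-p_Q)+\min\Big\{1,\sum_Q(\lambda_Q^N)^{1+\eps}\Big\}.
\]
On $W$, the variance of $\Phi_j(\xi)$ and $-\Gamma_Q(\xi,\xi)$ both equal $j\log2+O_\delta(1)$. By Jensen's inequality,
\[
E\sum_Q\lambda_Q^{1+\eps}\le C(\delta,u)\,2^{-j\eps(2-(1+\eps)\gamma^2/2)},
\]
which tends to zero as $j\uparrow\infty$ for small $\eps$, because $\gamma<2$. So (\ref{out})--(\ref{sec}) yield
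\[
\limsup_{j\uparrow\infty}\limsup_{N\uparrow\infty}\big|P(M_N\le m_N+u)-Ee^{-\sum_Q\lambda_Q}\big|\le C(u)\delta.
\]
Applying (\ref{lqg}) in each $Q$ shows that $\sum_Q\lambda_Q=c_0e^{-\theta u}E[\mu_\gamma(W)|\Phi_j]$, and we have
$E\mu_\gamma(D\setminus W)\le C\delta$. The $\sigma$-algebras of the fields $\Phi_j$ increase to that of $\Phi$, so
$E[\mu_\gamma(D)|\Phi_j]\to\mu_\gamma(D)$ in $L^1$. Letting $\delta\downarrow0$ gives the theorem with
$c_0\mu_\gamma(D)$ in place of $\mu_\gamma(D)$. The factor $c_0$ is removed by adding $\frac1\theta\log c_0$ to $m_N$.

\bigskip

{\sc Proof of Corollary \ref{C1}}. Let $\bar p:=1-p\le0.2$. We bound $a_h$ from below by means of a flow. For a dual site
$z$ let $\mathcal D$ be its dual cluster, $\psi(z)$ the average of the second coordinate over the sites of $\mathcal D$,
and $\chi(z):=\psi(z)-z_2$, which is a stationary field. The rotated gradient of $\psi$ is a stationary divergence-free
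flow of mean $e_1$ that vanishes on closed edges. Testing it against $e_1+\nabla\phi$ in (\ref{ah}) and using the
Cauchy--Schwarz inequality, we get
\[
\frac1{a_h}\le\EE|\nabla\psi|^2=1+\EE|\nabla\chi|^2\le1+8\,\EE\chi^2.
\]
The average of $(y_2-z_2)^2$ over $y\in\mathcal D$ equals $\chi(z)^2$ plus the average of $\chi^2$ over $\mathcal D$. By
translation invariance, both terms have expectation $\EE\chi^2$. By the symmetry between the coordinates,
\[
4\,\EE\chi^2=\EE\frac1{|\mathcal D|}\sum_{y\in\mathcal D}|y-z|^2.
\]
Each $y\ne z$ in $\mathcal D$ is the end of a self-avoiding path in $\mathcal D$ of some length $l$, and then
$|\mathcal D|\ge l+1$. There are $4\cdot3^{l-1}$ non-backtracking paths of length $l$ from $z$. Their mean square
displacement is at most $2l-1$, since steps that are $i$ apart have mean scalar product $3^{-i}$. Hence
\[
\frac1{a_h}\le\Psi(\bar p):=1+\frac83\sum_{l\ge1}\frac{2l-1}{l+1}(3\bar p)^l .
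\]
One has $\Psi(10^{-3})<1.01$, $\Psi(0.1)<1.8$ and $\Psi(0.2)<4.8$. The function $\Psi$ increases in $\bar p$, while the
bound (\ref{snake}) decreases. For $\bar p$ in $[10^{-5},10^{-3}]$, $[10^{-3},0.1]$ and $[0.1,0.2]$, the ratio
$\kappa/a_h$ is therefore at most $1.01\cdot11.52$, $1.8\cdot6.91$ and $4.8\cdot2.41$, respectively. All three numbers are
smaller than $12.5<4\pi$.

\bigskip

{\sc Proof of Corollary \ref{C2}}. Consider a finite connected graph with $\mathsf e$ edges and maximal effective
resistance $R$, and let $\mathsf M$ be the expected maximum of its free field pinned at the starting vertex. Zhai
\cite[Theorem 1.1]{Zh} proved that, with universal constants and for $\lambda\ge C$, the cover time differs from
$\mathsf e\mathsf M^2$ by more than $\mathsf e(\sqrt{\lambda R}\,\mathsf M+\lambda R)$ with probability at most
$Ce^{-c\lambda}$. For our graph, $R=O(n)$ by (\ref{var}), $\mathsf M=(m_*+o(1))n$ by Theorem \ref{T2}, and
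$\mathsf e/N^2\to8\,\PP(0\in\CC,\ \omega_{0e_1}=1)$ by the ergodic theorem. We take $\lambda=\sqrt n$.

\bigskip

{\sc Proof of Lemma \ref{L}}. The function $G_U(\cdot,x)+a_x$ is harmonic in $\CC\cap U$, since the fluxes of the two terms
at $x$ cancel, and it equals $a_x$ outside $U$. Hence
\[
G_U(y,x)=\sum_zH_U(y,z)a_x(z)-a_x(y)=g\Gamma_U(y,x)+K(x)-a_x(y)+O(\rho^{-\frac12})
\]
by (\ref{pot}). Taking $y=x$ gives (\ref{G1}), using (\ref{pot}) once more gives (\ref{G2}), and subtracting the formulas
for $U'$ and $U$ gives (\ref{G3}).

\medskip

For (\ref{G4}), fix $\xi\in Q$. The function $\Gamma_Q(\cdot,\xi)$ is a uniform limit on $\bar Q$ of harmonic polynomials.
Up to a constant, each of these is a single layer potential on the circle of radius $3$. So $\Gamma_Q(\cdot,\xi)$ is a
uniform limit on $\bar Q$ of finite sums $c+\sum_ic_i\log|\cdot-\xi_i|$ with $|\xi_i|=3$. By the ergodic theorem there are
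$z_i\in\CC$ with $z_i/N\to\xi_i$, and by the Borel--Cantelli lemma $r_*\le\sqrt N$ on $B_{4N}$ for large $N$. The function
$(a_{z_i}-K(z_i))/g-\log N$ is harmonic in $\CC\cap D_N$, and by (\ref{pot}) its value at $y\in\CC\cap[-N,N]^2$ is
$\log|\frac yN-\xi_i|+o(1)$, uniformly in $y$. The maximum principle now gives
\[
\sum_zH_{Q_N}(y,z)\log|\tfrac zN-\xi|=\Gamma_Q(\tfrac yN,\xi)+o(1)
\]
uniformly in $y\in\CC\cap Q_N$. On compact subsets of $Q$, the sum and $\Gamma_Q(\frac yN,\xi)$ are uniformly Lipschitz in
$\xi$. So the convergence is locally uniform in $\xi$, which proves (\ref{G4}).

\end{document}
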